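\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\D{\mathcal D}
\def\cP{\mathcal P}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Forcing critical regularity in finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use dynamical forcing to build finitely presented groups whose algebra prescribes how smoothly they can act on a one--manifold. For each rational $r>1$ we construct a group of type $F_\infty$ which acts faithfully on the interval and on the circle by $C^\alpha$ diffeomorphisms for all $\alpha<r$, but has no faithful $C^r$ action. Hence any two degrees of smoothness $1\le\alpha<\beta$ are distinguished by a finitely presented group. This answers a question of Kim and Koberda.

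As a second application, we answer another of their questions by constructing a finitely generated group which has a faithful $C^k$ action for every finite $k$, and no faithful $C^\infty$ action.
\end{abstract}

\maketitle

\section{Introduction}

A group which acts faithfully on the interval or the circle usually does so in many ways, and one would like to know how smooth the best of these actions is. The supremum of those $\alpha$ for which there is a faithful $C^\alpha$ action is the {\em critical regularity} of the group. Kim and Koberda \cite{KK} proved that every real number $r\ge1$ is the critical regularity of a finitely generated group, and Mann and Wolff \cite{MW} gave another approach to such examples. In these constructions the generators are prescribed at infinitely many scales, and for reasons of cardinality most of the groups cannot be finitely presented.

In this paper we show that finitely many relations are enough to detect every degree of smoothness. The earlier finitely presented examples known to us concern regularity at most $C^2$. Nonabelian nilpotent groups have no faithful $C^2$ action on the interval \cite{PT}, and their critical regularities are studied in \cite{CJN,JNR,EK}. Other examples are right--angled Artin groups \cite{BKK,KKR}. We know of no earlier finitely presented group with a faithful $C^2$ action and no faithful $C^\infty$ action.

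Our method is the {\em dynamical forcing} of Calegari \cite{Cal}. To obtain a group with no faithful $C^1$ action on the circle, he adjoins generators which conjugate given elements to their squares. These relations force fixed points in every action, and the fixed points obstruct smoothness. Here we place such a relation at every vertex of a binary tree. This forces a tree of disjoint intervals, each carrying a translation number. We then adjoin a self--similar element whose translation numbers on these intervals are forced to decay no faster than a prescribed rate. The self--similarity is also what makes the group finitely presented.

\subsection{Statement of results}

For a real number $\alpha\ge 1$, a map is $C^\alpha$ if it is $C^{\lfloor\alpha\rfloor}$ and, when $\alpha$ is not an integer, its top derivative is H\"older with exponent $\alpha-\lfloor\alpha\rfloor$. A group has {\em type $F_\infty$} if it has a classifying space with finitely many cells in each dimension. Such a group is finitely presented.

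In \S2 we construct our groups and their actions, and in \S3 we establish their finiteness properties. In \S4 we show that no other action is smoother, and obtain:

\begin{thmA}
Let $r>1$ be rational, or let $r=1+\log_2\frac{1+\sqrt5}{2}$. There is a group $G$ of type $F_\infty$ such that
\begin{enumerate}
\item for every $1\le\alpha<r$, the group $G$ acts faithfully on $[0,1]$ and on $S^1$ by orientation preserving $C^\alpha$ diffeomorphisms;
\item no finite index subgroup of $G$ acts faithfully by $C^r$ diffeomorphisms on a compact $1$--manifold.
\end{enumerate}
\end{thmA}

For $M=[0,1]$ or $S^1$, let $\mathcal G^\alpha(M)$ be the class of countable groups which embed in $\mathrm{Diff}^\alpha_+(M)$. At the end of \cite{KK}, Kim and Koberda ask for which $\alpha$ and $\beta$ the class $\mathcal G^\alpha(M)\setminus\mathcal G^\beta(M)$ contains a finitely presented group, or a group of type $F_n$. Taking a rational $r$ between $\alpha$ and $\beta$ gives a complete answer.

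\begin{corB}
For all $1\le\alpha<\beta\le\infty$, and for $M=[0,1]$ or $S^1$, the class $\mathcal G^\alpha(M)\setminus\mathcal G^\beta(M)$ contains a group of type $F_\infty$.
\end{corB}

They also ask whether a finitely generated group can belong to $\mathcal G^k(M)$ for all finite $k$ without belonging to $\mathcal G^\infty(M)$. The groups in Theorem~A depend on algebraic parameters. With a transcendental parameter instead, we obtain:

\begin{thmC}
There is a finitely generated group which, for every integer $k\ge1$, acts faithfully on $[0,1]$ and on $S^1$ by orientation preserving $C^k$ diffeomorphisms, but no finite index subgroup of which acts faithfully by $C^\infty$ diffeomorphisms on a compact $1$--manifold.
\end{thmC}

\subsection{Acknowledgements}

Besides \cite{Cal}, this paper borrows several ideas. Measuring regularity by the speed of a diffeomorphism on a summable family of intervals is the basic idea of \cite{KK}. The smooth action of Thompson's group is that of Ghys and Sergiescu \cite{GS}, and the flattening of the affine group is the trick of Muller and Tsuboi \cite{Ts}. Thompson groups with self--similar labels were studied by Tanushevski \cite{Tan} and by Witzel and Zaremsky \cite{WZ}, and \S3 follows the method of Brown \cite{Br}. Lemma~\ref{finite} belongs to the rigidity theory of Baumslag--Solitar groups in \cite{CC,GL,BMNR}. Controlling distortion along random words is an idea of Deroin, Kleptsyn and Navas \cite{DKN}.

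\section{A self--similar group of diffeomorphisms}

\subsection{The group $G$}

Let $\D$ be the set of dyadic rationals in $(0,1]$, and let $X=\D\times\R$. We call the sets $\{y\}\times\R$ {\em lines}, and order them from left to right by $y$. Define injections $f_0,f_1:X\to X$ by
$$f_i(y,x)=\bigl((y+i)/2,\;x\bigr).$$
A {\em word} is a finite, possibly empty, string $w=w_1\cdots w_n$ of $0$s and $1$s, and $|w|=n$. We put $f_w=f_{w_1}\cdots f_{w_n}$, and use the same notation for any other pair of maps or numbers indexed by $0$ and $1$. The map $f_1$ is the identity on the line $J=\{1\}\times\R$. Every other line is $K_w=f_wf_0(J)$ for exactly one word $w$.

A {\em subdivision} of size $n$ is a list of words $w(1),\dots,w(n)$ such that the sets $f_{w(j)}(X)$ partition $X$, from left to right. Thompson's group $F$ consists of the permutations $g$ of $X$ with $gf_{v(j)}=f_{w(j)}$ for all $j$, where $(v(j))$ and $(w(j))$ are subdivisions of the same size. It is finitely generated. Its commutator subgroup $F'$ is infinite and simple, and consists of the elements which are trivial near both ends of $\D$; see \cite{CFP}.

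Let $\A$ be the group of all permutations of $X$ which preserve each line and act on it by an increasing affine map. It is normalized by $F$. For $\ell\in\A$, let $\ell_{[w]}\in\A$ be equal to $f_w\ell f_w^{-1}$ on $f_w(X)$, and to the identity elsewhere.

Fix two {\em weights} $\lambda_0,\lambda_1\in(0,1)$. Their {\em exponent} is the unique $r>1$ for which
\begin{equation}\label{exponent}
\theta_0+\theta_1=1,\qquad\text{where }\theta_i=\lambda_i^{1/(r-1)}.
\end{equation}
For $t\in\R$, let $a^t\in\A$ translate each line $K_w$ by $\lambda_wt$, and fix $J$ pointwise. Let $\B<\A\rtimes F$ be generated by $F$, the elements of $\A$ supported on a single line, and all the elements $(a^t)_{[w]}$.

Suppose now that the weights are algebraic integers, so that $\Lambda=\Z[\lambda_0,\lambda_1]$ is free abelian of finite rank. Let $H<\A$ consist of the elements supported on $J$ which act there by $x\mapsto 2^jx+t$, with $j\in\Z$ and $t\in\Lambda[1/2]$. Write $h_t\in H$ for translation by $t$, and put
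$$L=\{a^th \mid t\in\Lambda,\ h\in H\}\cong\Lambda\times H.$$
The group $L$ is self--similar, in the sense that
\begin{equation}\label{selfsimilar}
(a^th)f_0=f_0\,(a^{\lambda_0t}h_t),\qquad (a^th)f_1=f_1\,(a^{\lambda_1t}h).
\end{equation}

\begin{defn}
$G=G(\lambda_0,\lambda_1)$ is the set of permutations $g$ of $X$ for which there are subdivisions $(v(j))$, $(w(j))$ of the same size with $gf_{v(j)}\in f_{w(j)}L$ for all $j$.
\end{defn}

By \eqref{selfsimilar}, in this description we may replace $v(j)$ by $v(j)0,v(j)1$ and $w(j)$ by $w(j)0,w(j)1$. Any two subdivisions have a common refinement, so $G$ is a group. It is generated by $F$ and the elements $\ell_{[w]}$ with $\ell\in L$. In particular $G<\B$.

\subsection{Smoothing}

\begin{prop}\label{smooth}
Let $\lambda_0,\lambda_1\in(0,1)$ be any weights, with exponent $r$, and let $1\le\alpha<r$. Then $\B$ is isomorphic to a group of $C^\alpha$ diffeomorphisms of $\R$ supported in $[0,1]$. In particular it acts faithfully by orientation preserving $C^\alpha$ diffeomorphisms on $[0,1]$ and on $S^1$.
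\end{prop}

\begin{proof}
Since $\lambda_i\theta_i^{1-\alpha}=\theta_i^{r-\alpha}<1$, we can choose $0<m_i<\theta_i$ with
\begin{equation}\label{decay}
\lambda_im_i^{1-\alpha}<1\qquad(i=0,1).
\end{equation}
Choose $C^\infty$ diffeomorphisms $\bar f_0,\bar f_1$ of $\R$ which take $[0,1]$ onto $[0,\theta_0]$ and $[\theta_0,1]$ respectively, such that $m_i\le D\bar f_i\le1$, and $D\bar f_i=1$ outside a compact subset of $(0,1)$. Then $\bar f_0$ is the identity near $0$, and $\bar f_1$ is the identity on some interval $\bar J=(y_0,1)\subset(0,1)$.

Choose a $C^\infty$ diffeomorphism $\phi:\bar J\to\R$ which equals $-\exp\exp(1/(y-y_0))$ near $y_0$ and $\exp\exp(1/(1-y))$ near $1$. The vector fields $\partial_x$ and $x\partial_x$ pull back to $(1/D\phi)\partial_y$ and $(\phi/D\phi)\partial_y$, which vanish to infinite order at both ends of $\bar J$. So the affine group acts through $\phi$ by $C^\infty$ diffeomorphisms of $\R$ which are trivial outside $\bar J$.

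Define $\iota:X\to(0,1)$ by $\iota(f_w(1,x))=\bar f_w(\phi^{-1}(x))$. This is well defined because $f_1$ and $\bar f_1$ are trivial on $J$ and $\bar J$. Two distinct lines can be written as $f_v(J)$ and $f_w(J)$ with $v\ne w$ of the same length, so their images are disjoint open intervals. Let $\A$ act on $\iota(X)$ through $\iota$, and trivially elsewhere. This is an action by homeomorphisms, in which the elements supported on a single line are $C^\infty$.

Let the element of $F$ given by $(v(j))$ and $(w(j))$ act by $\bar f_{w(j)}\bar f_{v(j)}^{-1}$ on $\bar f_{v(j)}[0,1]$, and trivially outside $[0,1]$. Refining the subdivisions does not change this map, so we get an action of $F$, for which $\iota$ is equivariant. The map is the identity near $0$ and $1$. Two consecutive words of $(v(j))$ have the form $v01\cdots1$ and $v10\cdots0$, and the corresponding words of $(w(j))$ have the form $w01\cdots1$ and $w10\cdots0$. Near the junction $\bar f_v(\theta_0)$, both pieces of the map agree with $\bar f_w\bar f_v^{-1}$. So $F$ acts by $C^\infty$ diffeomorphisms.

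Together these give an action of $\A\rtimes F$, which is faithful since it is faithful on $\iota(X)$. As $(a^t)_{[w]}$ acts as $\bar f_wa^t\bar f_w^{-1}$, it remains to show that $a^t$ is $C^\alpha$.

Let $\xi_w$ be the smooth vector field on $\R$ which generates the translations of $\iota(K_w)$ and vanishes elsewhere. Then $\xi_{iw}=(\bar f_i)_*\xi_w$. Write $\|\xi\|_k=\sup|D^k\xi|$. Differentiating $\xi_{iw}\circ\bar f_i=D\bar f_i\cdot\xi_w$ gives $\|\xi_{iw}\|_0\le\|\xi_w\|_0$ and
$$\|\xi_{iw}\|_k\le m_i^{1-k}\|\xi_w\|_k+C_k\sum_{j<k}\|\xi_w\|_j\qquad(k\ge1),$$
with $C_k$ independent of $w$. Set $B_0(w)=\|\xi_w\|_0$ and $B_k(w)=m_w^{k-1}\|\xi_w\|_k$ for $k\ge1$. Then $B_k(iw)\le B_k(w)+C_k\sum_{j<k}B_j(w)$, so by induction $B_k(w)=O((1+|w|)^k)$.

Write $\alpha=k+\gamma$ with $k$ an integer and $0\le\gamma<1$. The $\gamma$--H\"older seminorm of $D^k\xi$ is at most $2\|\xi\|_k^{1-\gamma}\|\xi\|_{k+1}^\gamma$. Therefore
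$$\|\xi_w\|_{C^\alpha}\le C(1+|w|)^{k+1}m_w^{1-\alpha}.$$
The fields $\xi_w$ are nonzero on disjoint intervals, so
$$\Bigl\|\sum_{|w|=n}\lambda_w\xi_w\Bigr\|_{C^\alpha}\le 2C(1+n)^{k+1}\bigl(\max_i\lambda_im_i^{1-\alpha}\bigr)^n.$$
By \eqref{decay}, the series $\sum_w\lambda_w\xi_w$, summed by levels, converges in $C^\alpha$ to a vector field supported in $[0,1]$. Its flow consists of $C^\alpha$ diffeomorphisms, and the time $t$ map is $a^t$.
\end{proof}

\section{Finiteness properties of $G$}

\subsection{Brown's criterion}

We use the following theorem \cite[Corollary 3.3]{Br}.

\begin{thm}[Brown]\label{brown}
Let $\Gamma$ act on a contractible complex, with cell stabilizers of type $F_\infty$. Suppose the complex is an increasing union of invariant subcomplexes $Y_n$, each finite modulo $\Gamma$, and that the connectivity of the pair $(Y_n,Y_{n-1})$ tends to infinity. Then $\Gamma$ has type $F_\infty$.
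\end{thm}

Given nonempty disjoint sets $V_1,\dots,V_m$, let $\Sigma(V_1,\dots,V_m)$ be the flag complex on their union in which a vertex of $V_i$ and a vertex of $V_j$ are adjacent exactly when $|i-j|\ge2$.

\begin{lem}\label{connectivity}
If $m\ge3k+4$, then $\Sigma(V_1,\dots,V_m)$ is $k$--connected.
\end{lem}
\begin{proof}
For $k=-1$ this says that the complex is nonempty. Let $k\ge0$ and use induction. Deleting the vertices in $V_2$ leaves the join $V_1*\Sigma(V_3,\dots,V_m)$, which is $k$--connected. Restoring them attaches cones along the $(k-1)$--connected subcomplex $\Sigma(V_4,\dots,V_m)$, and this preserves $k$--connectivity.
\end{proof}

\subsection{The poset of tilings}

\begin{prop}\label{Finfty}
If the weights are algebraic integers, then $G$ has type $F_\infty$.
\end{prop}
\begin{proof}
The group $H$ is an ascending HNN extension of $\Lambda$. So $H$, and hence every power $L^n$, has a finite classifying space.

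A {\em chart} is a map $\pi=gf_w:X\to X$ with $g\in G$, and a {\em tile} is a coset $\pi L$ of a chart. A {\em tiling} of size $n$ is a list of tiles $\pi_1L,\dots,\pi_nL$ whose images $\pi_j(X)$ partition $X$, from left to right. To {\em split} a tile $\pi L$ is to replace it by the two tiles $\pi f_0L,\pi f_1L$. This is well defined by \eqref{selfsimilar}. Write $x\le y$ if the tiling $y$ is obtained from $x$ by successive splittings, and let $\cP$ be the resulting poset. The group $G$ acts on $\cP$ on the left.

For each chart $\pi$ and every sufficiently long word $v$, we have $\pi f_vL=f_wL$ for some word $w$. So every tiling can be split into a {\em standard} tiling $(f_{w(j)}L)$ given by a subdivision. Hence $\cP$ is directed, and its order complex $|\cP|$ is contractible.

Given tilings $(\pi_jL)$ and $(\pi_j'L)$ of the same size, let $g$ be equal to $\pi_j'\pi_j^{-1}$ on $\pi_j(X)$. Splitting both tilings in the same way until they are standard shows that $g\in G$. So $G$ is transitive on the tilings of size $n$. The stabilizer of a standard tiling of size $n$ is isomorphic to $L^n$, and fixes every larger tiling by \eqref{selfsimilar}. Thus every simplex of $|\cP|$ has stabilizer isomorphic to a power of $L$. Let $Y_n\subset|\cP|$ be spanned by the tilings of size at most $n$. It is finite modulo $G$, since only finitely many such tilings lie above a given one.

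The complex $Y_n$ is obtained from $Y_{n-1}$ by coning off $|\cP_{<y}|$ for each tiling $y$ of size $n$. By theorem~\ref{brown}, it suffices to show that the connectivity of $|\cP_{<y}|$ tends to infinity with $n$.

For $1\le i<n$, let $V_i$ be the set of tilings which give $y$ when their $i$th tile is split. Call these {\em merges at position $i$}. Each $V_i$ is nonempty, by transitivity. The cones $|\cP_{\le z}|$, where $z$ ranges over all merges, cover $|\cP_{<y}|$.

If $x<y$, then $y$ is obtained from $x$ along a unique binary forest, because for a chart $\pi$ the set $\pi f_w(X)$ determines $w$. The tilings between $x$ and $y$ correspond to the subforests with the same roots, and the merges above $x$ correspond to the removal of a terminal caret. So the positions of distinct merges above $x$ differ by at least $2$, and performing any set of them simultaneously gives a tiling $\ge x$. Conversely, merges whose positions differ pairwise by at least $2$ involve disjoint pairs of tiles, and can be performed simultaneously.

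It follows that a finite family of the posets $\cP_{\le z}$ has nonempty intersection exactly when the merges $z$ span a simplex of $\Sigma(V_1,\dots,V_{n-1})$, and that the intersection then has a greatest element. The nerve theorem \cite[Theorem 10.6]{Bj} says that a complex covered by subcomplexes, all of whose nonempty finite intersections are contractible, is homotopy equivalent to the nerve of the cover. So $|\cP_{<y}|\simeq\Sigma(V_1,\dots,V_{n-1})$, and lemma~\ref{connectivity} completes the proof.
\end{proof}

\section{Forcing critical regularity}

\subsection{Baumslag--Solitar relations and bumps}

In this subsection and the next, $M$ is $[0,1]$ or $\R/\Z$, and all maps are orientation preserving $C^1$ diffeomorphisms of $M$. If $f$ has a fixed point, then it has no other periodic points, and we call the components of the complement of its fixed set the {\em bumps} of $f$.

For an open interval $I$ preserved by $f$, and for any $g$, put
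$$\Delta(f,I)=\sup_{x\in I}\frac{|f(x)-x|}{|I|},\qquad \dist(g,I)=\sup_{x,y\in I}\bigl|\log Dg(x)-\log Dg(y)\bigr|,$$
where displacement is measured inside $I$. The mean value theorem gives
\begin{equation}\label{meanvalue}
\Delta(f,I)\le\sup_I|Df-1|,\qquad \Delta(gfg^{-1},gI)\ge\exp(-\dist(g,I))\,\Delta(f,I).
\end{equation}

\begin{defn}
A {\em Baumslag--Solitar pair} is a pair $(\sigma,\tau)$ such that $\tau$ is nontrivial and has a fixed point, and $\sigma\tau\sigma^{-1}=\tau^q$ for some integer $q\ge2$.
\end{defn}

\begin{lem}\label{finite}
If $(\sigma,\tau)$ is a Baumslag--Solitar pair, then $\tau$ has finitely many bumps, and $\sigma$ permutes them.
\end{lem}
\begin{proof}
The maps $\tau$ and $\tau^q$ have the same bumps, so $\sigma$ permutes these. Each bump $I$ contains a point where $D\tau=1$. So as $|I|\to0$, uniform continuity gives $\inf_ID\tau\to1$ and $\dist(\sigma^{-1},I)\to0$. For $x\in I$ we have
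$$|\tau^q(x)-x|\ge|\tau^2(x)-\tau(x)|+|\tau(x)-x|\ge(1+\inf_ID\tau)\,|\tau(x)-x|.$$
Since $\tau=\sigma^{-1}\tau^q\sigma$, it follows from \eqref{meanvalue} that there is an $\epsilon>0$ such that
$$\Delta(\tau,\sigma^{-1}I)\ge\tfrac32\,\Delta(\tau,I)\qquad\text{whenever }|I|<\epsilon.$$
But $0<\Delta(\tau,I)\le1$ for every bump. So the backward orbit of any bump returns infinitely often to the finite set of bumps of length at least $\epsilon$. Hence every orbit of bumps is finite and meets this finite set.
\end{proof}

Next we recall translation numbers; see \cite{Nav}. Let $I$ be a bump of $\tau$, and identify $I$ with $\R$ so that $\tau(x)=x+1$. If $z$ commutes with $\tau$ and preserves $I$, put $\chi_\tau(z)=\lim z^n(0)/n$. This number vanishes exactly when $z$ has a fixed point in $I$. It is additive on commuting elements, and unchanged when $I,\tau,z$ are conjugated simultaneously. If $I$ is also a bump of $\tau'$, and $\tau,\tau',z$ commute pairwise, then $\chi_{\tau'}(z)=\chi_\tau(z)/\chi_\tau(\tau')$.

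\begin{lem}\label{centralizer}
Let $(\sigma,\tau)$ be a Baumslag--Solitar pair, let $N$ be the factorial of the number of bumps of $\tau$, and let $I$ be one of these bumps.
\begin{enumerate}
\item If $z$ commutes with $\tau$, then $z^N$ preserves $I$.
\item If $z$ commutes with $\sigma$ and $\tau$ and preserves $I$, then $\chi_\tau(z)=0$.
\item If $(\sigma',\tau')$ is another Baumslag--Solitar pair, and $\tau'$ commutes with $\sigma$ and $\tau$, then the bumps of $\tau'$ are disjoint from $I$.
\item There is an $\eta>0$ such that $\Delta(z,I)\ge\eta\min(1,|\chi_\tau(z)|)$ for all $z$ which commute with $\tau$ and preserve $I$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) holds because $z$ permutes the bumps of $\tau$.

(2) The map $\sigma^N$ preserves $I$, commutes with $z$, and conjugates $\tau$ to $\tau^{q^N}$. So $\chi_\tau(z)=q^{-N}\chi_\tau(z)$.

(3) The map $\tau'$ permutes the finitely many endpoints of bumps of $\tau$. Having a fixed point, it fixes them all. The same holds with $\tau$ and $\tau'$ exchanged. So a bump of $\tau'$ which meets $I$ is equal to $I$. But $\tau'$ has a fixed point in $I$ by (2).

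(4) Since $\Delta(z^{-1},I)=\Delta(z,I)$, we may assume that $\chi=\chi_\tau(z)>0$. Fix $x\in I$ and let $n=\lfloor1/\chi\rfloor+1\le2/\min(1,\chi)$. Then $\chi_\tau(z^n)>1$, so $\tau(x)$ lies between $x$ and $z^n(x)$. Hence $n\,\Delta(z,I)\,|I|\ge|\tau(x)-x|$, and we may take $\eta=|\tau(x)-x|/(2|I|)$.
\end{proof}

\subsection{Distortion and summability}

Fix a real number $\beta>1$, and write $\beta=k+\gamma$ with $k\ge1$ an integer and $0<\gamma\le1$. The only property of $C^\beta$ maps which we use is that their $k$th derivative is $\gamma$--H\"older.

\begin{lem}\label{rolle}
If a $C^\beta$ diffeomorphism $f$ preserves each member of a family $\mathcal I$ of disjoint open intervals, then $\sum_{I\in\mathcal I}\Delta(f,I)^{1/(\beta-1)}<\infty$.
\end{lem}
\begin{proof}
Cutting the circle at a fixed point, we may assume $M=[0,1]$. Let $I_1<\dots<I_n$ be members of $\mathcal I$. For $j\le n-k+1$, let $U_j$ be the convex hull of $I_j\cup\dots\cup I_{j+k-1}$. The function $\varphi=Df-1$ has a zero in each $I_i$, and so has $k$ zeros in $U_j$. By Rolle's theorem, each of $\varphi,D\varphi,\dots,D^{k-1}\varphi$ vanishes somewhere in $U_j$. The last of these is $\gamma$--H\"older, with some constant $C$. Integrating $k-1$ times gives $|\varphi|\le C|U_j|^{\beta-1}$ on $U_j$, and so $\Delta(f,I_j)\le C|U_j|^{\beta-1}$.

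No point lies in more than $k$ of the $U_j$, so $\sum|U_j|\le k$. Each of the remaining terms is at most $1$. Thus the sum over $I_1,\dots,I_n$ is at most $kC^{1/(\beta-1)}+k$.
\end{proof}

The next proposition is the forcing statement behind both theorems. It assumes nothing about the positions of the intervals on which the various elements act.

\begin{prop}\label{forcing}
Let $g_0,g_1,\sigma,\tau$ be $C^\beta$ diffeomorphisms of $M$. Suppose that $(\sigma,\tau)$ is a Baumslag--Solitar pair, and that the groups $g_w\langle\sigma,\tau\rangle g_w^{-1}$ commute with each other for distinct words $w$. Let $N$ and $I$ be as in lemma~\ref{centralizer}, and let $p_0,p_1>0$ have sum $1$. Then there is a set $W$ of words with
$$\sum_{w\in W,\ |w|=n}p_w\ge\frac12\qquad\text{for all }n,$$
such that every $C^\beta$ diffeomorphism $f$ which commutes with all the $g_w\tau g_w^{-1}$ satisfies
$$\sum_{w\in W}\min\bigl(1,|\chi_\tau(g_w^{-1}f^Ng_w)|\bigr)^{1/(\beta-1)}<\infty.$$
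\end{prop}
\begin{proof}
The interval $I_w=g_w(I)$ is a bump of $g_w\tau g_w^{-1}$. By lemma~\ref{centralizer}(3), these intervals are pairwise disjoint. The functions $\log Dg_i$ are $\gamma$--H\"older, with some constant $C$. By the chain rule, for $w=w_1\cdots w_n$,
$$\dist(g_w,I)\le C\sum_{j=1}^n|I_{w_{j+1}\cdots w_n}|^\gamma.$$
Give each word $w$ of length $n$ the probability $p_w$, and let $p=\max(p_0,p_1)<1$. By concavity, and since $\sum_v|I_v|\le1$, the expected value of $\dist(g_w,I)$ is at most
$$C\sum_{i\ge0}\Bigl(\sum_{|v|=i}p_v|I_v|\Bigr)^\gamma\le C\sum_{i\ge0}p^{i\gamma}=:E<\infty.$$
Let $W=\{w\mid\dist(g_w,I)\le2E\}$. The first assertion is Markov's inequality.

By lemma~\ref{centralizer}(1), the map $f^N$ preserves every $I_w$. For $w\in W$, \eqref{meanvalue} and lemma~\ref{centralizer}(4) give
$$\Delta(f^N,I_w)\ge\exp(-2E)\,\eta\,\min\bigl(1,|\chi_\tau(g_w^{-1}f^Ng_w)|\bigr).$$
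Now apply lemma~\ref{rolle} to $f^N$.
\end{proof}

\subsection{Forcing translation numbers}\label{setup}

We now find this configuration inside $\B$. Let $u$ be the word $01$. Since $f_u(X)$ is away from both ends of $\D$, there are $g_0,g_1\in F'$ with $g_if_u=f_{ui}$. Then $g_wf_u=f_{uw}$ for every word $w$. Define
\begin{itemize}
\item $b^t=(a^t)_{[u]}$, which translates each line $K_{uw}$ by $\lambda_wt$;
\item $c^t$, the translation by $t$ supported on the single line $K_u$;
\item $d$, the dilation $x\mapsto2x$ supported on $K_u$.
\end{itemize}
Then $dc^td^{-1}=c^{2t}$. The groups $g_w\langle d,c^1\rangle g_w^{-1}$ are supported on the distinct lines $K_{uw}$, so they commute with each other. Each $b^t$ commutes with every $g_wc^1g_w^{-1}$. Moreover
\begin{equation}\label{restriction}
g_w^{-1}b^tg_w=c^{\lambda_wt}z,
\end{equation}
where $z=z(w,t)$ is trivial on $K_u$, and therefore commutes with everything supported on $K_u$.

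Let $P<\B$ contain $F$, $c^1$ and $d$, and suppose that a finite index subgroup $\Gamma<P$ acts faithfully by $C^\beta$ diffeomorphisms on a compact $1$--manifold. Shrinking $\Gamma$, we may assume that it is normal, of some index $e$, and that it preserves each component together with its orientation. It contains the $e$th power of every element of $P$. It also contains the infinite simple group $F'$, and hence $g_0$ and $g_1$.

Choose a component $M$ on which $c^e$ acts with infinite order. From now on we regard elements of $\Gamma$ as diffeomorphisms of $M$. Put
$$q=2^e,\qquad s=e(q-1),\qquad \sigma=d^e,\qquad \tau=c^s.$$
We have $\sigma c^e\sigma^{-1}=(c^e)^q$. If $M$ is a circle, then as in \cite{Cal} this forces $\rot(c^e)=q\rot(c^e)$, so $\tau$ has rotation number zero and has a fixed point. In either case $(\sigma,\tau)$ is a Baumslag--Solitar pair, and the hypotheses of proposition~\ref{forcing} hold. Fix $N$ and $I$ as there.

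\begin{lem}\label{forced}
If $b^t$ and $c^{\lambda_wt}$ belong to $\Gamma$, then
$\chi_\tau(g_w^{-1}b^{Nt}g_w)=\chi_\tau(c^{N\lambda_wt})$.
\end{lem}
\begin{proof}
The element $z$ in \eqref{restriction} lies in $\Gamma$, and commutes with $\sigma$, $\tau$ and $c^{\lambda_wt}$. By lemma~\ref{centralizer}, both $c^{N\lambda_wt}$ and $z^N$ preserve $I$, and $\chi_\tau(z^N)=0$. The lemma follows from additivity.
\end{proof}

\subsection{Galois conjugates and finite critical regularity}

In an arbitrary action, $t\mapsto\chi_\tau(c^t)$ is additive where it is defined, but need not be continuous. For example, it might be a Galois embedding of $\Lambda$. We choose the weights so that this freedom cannot make the action smoother.

\begin{defn}
The weights are {\em admissible} if they are algebraic integers, and $|\nu(\lambda_i)|\ge\lambda_i$ for $i=0,1$ and every field embedding $\nu:\Q(\lambda_0,\lambda_1)\to\C$.
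\end{defn}

\begin{exa}\label{golden}
Let $\omega=(\sqrt5-1)/2$. Then $\omega+\omega^2=1$, and the other conjugate of $\omega$ is $-1/\omega$. For a positive rational $\rho$, the number $\omega^\rho$ is an algebraic integer, and each of its conjugates has modulus $\omega^\rho$ or $\omega^{-\rho}$. So for rational $r>1$, the weights
$$\lambda_0=\omega^{r-1},\qquad\lambda_1=\omega^{2(r-1)}$$
are admissible. By \eqref{exponent}, their exponent is $r$. The weights $\lambda_0=\lambda_1=\omega$ are also admissible, and have exponent $1+\log_2\frac{1+\sqrt5}{2}$.
\end{exa}

\begin{thm}\label{obstruction}
If the weights are admissible, with exponent $r$, then no finite index subgroup of $G$ acts faithfully by $C^r$ diffeomorphisms on a compact $1$--manifold.
\end{thm}
\begin{proof}
Suppose otherwise. The group $G$ contains $F$ and $d$, and contains $b^t$ and $c^t$ for $t\in\Lambda$. So we may use the notation of \S\ref{setup}, with $P=G$ and $\beta=r$. As $e$ divides $s$, we have $b^{st},c^{st}\in\Gamma$ for all $t\in\Lambda$. Define
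$$\psi:\Lambda\to\R,\qquad\psi(t)=\chi_\tau(c^{Nst}).$$
This is a homomorphism, and $\psi(1)=N\ne0$.

The embeddings $\nu$ form a basis of $\mathrm{Hom}(\Lambda,\C)$, so $\psi=\sum_\nu\psi_\nu\,\nu$ with coefficients $\psi_\nu\in\C$ which are not all zero. The homomorphism $t\mapsto\psi(\lambda_wt)$ has coefficients $\psi_\nu\,\nu(\lambda_w)$, and $|\nu(\lambda_w)|\ge\lambda_w$ by admissibility. Let $t_1,\dots,t_m$ be a basis of $\Lambda$. All norms on $\mathrm{Hom}(\Lambda,\C)$ are equivalent, so there is an $\epsilon\in(0,1)$ with
$$\max_j|\psi(\lambda_wt_j)|\ge\epsilon\lambda_w\qquad\text{for all }w.$$

Apply proposition~\ref{forcing} with $p_i=\theta_i$, to each of $f=b^{st_1},\dots,b^{st_m}$. The set $W$ is the same for all of them. By lemma~\ref{forced},
$$\sum_{w\in W}\sum_{j=1}^m\min\bigl(1,|\psi(\lambda_wt_j)|\bigr)^{1/(r-1)}<\infty.$$
Hence $\sum_{w\in W}\theta_w=\sum_{w\in W}\lambda_w^{1/(r-1)}$ is finite. But the words of each length contribute at least $1/2$ to this sum, which is a contradiction.
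\end{proof}

\begin{thmA}
Let $r>1$ be rational, or let $r=1+\log_2\frac{1+\sqrt5}{2}$. There is a group $G$ of type $F_\infty$ such that
\begin{enumerate}
\item for every $1\le\alpha<r$, the group $G$ acts faithfully on $[0,1]$ and on $S^1$ by orientation preserving $C^\alpha$ diffeomorphisms;
\item no finite index subgroup of $G$ acts faithfully by $C^r$ diffeomorphisms on a compact $1$--manifold.
\end{enumerate}
\end{thmA}
\begin{proof}
Take $G=G(\lambda_0,\lambda_1)$, with the weights of example~\ref{golden}. It has type $F_\infty$ by proposition~\ref{Finfty}. Statement (1) follows from proposition~\ref{smooth}, and statement (2) is theorem~\ref{obstruction}.
\end{proof}

\subsection{Transcendental weights and infinite critical regularity}

A transcendental weight can be made as small as we like without changing the abstract group. One more generator then forces the translation numbers to decay at most exponentially, at a rate which depends on the action. We need two classical theorems, both proved in \cite{Nav}.

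\begin{thm}[Denjoy]
An orientation preserving $C^2$ diffeomorphism of the circle without periodic points is minimal.
\end{thm}

\begin{thm}[Kopell]
Let $f,g$ be commuting $C^2$ diffeomorphisms of $[0,1)$. If $f$ has no fixed point in $(0,1)$ and $g$ has one, then $g$ is the identity.
\end{thm}

\begin{thmC}
There is a finitely generated group which, for every integer $k\ge1$, acts faithfully on $[0,1]$ and on $S^1$ by orientation preserving $C^k$ diffeomorphisms, but no finite index subgroup of which acts faithfully by $C^\infty$ diffeomorphisms on a compact $1$--manifold.
\end{thmC}
\begin{proof}
Let $\lambda\in(0,1)$ be transcendental, and take $\lambda_0=\lambda_1=\lambda$. Let $\delta$ be the dilation $x\mapsto\lambda x$ supported on $K_u$, and put
$$Q_\lambda=\langle F,\,b^1,\,c^1,\,d,\,\delta\rangle<\B.$$
This group is finitely generated. It lies in the unrestricted wreath product $(H_\lambda)^{\D}\rtimes F$, where $H_\lambda$ consists of the maps $x\mapsto2^i\lambda^jx+t$ with $t\in\Z[1/2,\lambda^{\pm1}]$. If $\lambda'\in(0,1)$ is also transcendental, the substitution $\lambda\mapsto\lambda'$ defines an isomorphism $H_\lambda\to H_{\lambda'}$. The induced isomorphism of wreath products matches the generators of $Q_\lambda$ with those of $Q_{\lambda'}$. So the abstract group $Q_\lambda$ does not depend on $\lambda$. The exponent of the weights is $1+\log_2(1/\lambda)$, which is arbitrarily large. By proposition~\ref{smooth}, $Q_\lambda$ has the required $C^k$ actions.

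Now suppose that a finite index subgroup has a faithful $C^\infty$ action, and use the notation of \S\ref{setup} with $P=Q_\lambda$. We claim that some positive power of $\delta^e$ preserves $I$.

The map $\sigma^N$ preserves $I$. It is not trivial on any neighborhood in $I$ of an endpoint, since otherwise $\tau$ and $\tau^{q^N}$ would agree somewhere in $I$. So its fixed set is closed, nonempty and proper. This set is invariant under $\delta^e$, which commutes with $\sigma$. By Denjoy's theorem in the case of the circle, there is a positive multiple $l$ of $e$ such that $\delta^l$ has a fixed point. Suppose an endpoint of $I$ lies in a bump of $\delta^l$. Then $\sigma^N$ fixes that endpoint and preserves that bump, so by Kopell's theorem it is trivial on the bump. We have just excluded this. So $\delta^l$ fixes the endpoints of $I$, which proves the claim.

The elements
$$\tau_n=\delta^{ln}\tau\delta^{-ln}=c^{s\lambda^{ln}}\in\Gamma$$
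commute with each other, and all have $I$ as a bump. Put $\kappa=\chi_\tau(\tau_1)\ne0$. Conjugating by $\delta^{ln}$ gives
$$\kappa=\chi_{\tau_n}(\tau_{n+1})=\chi_\tau(\tau_{n+1})/\chi_\tau(\tau_n),$$
so $\chi_\tau(\tau_n)=\kappa^n$. By lemma~\ref{forced}, we have $\chi_\tau(g_w^{-1}b^{Ns}g_w)=N\kappa^n$ whenever $|w|=ln$.

Apply proposition~\ref{forcing} with $p_0=p_1=1/2$ and $f=b^s$. The set $W$ contains at least $2^{ln-1}$ words of length $ln$. Therefore
$$\sum_{n\ge0}2^{ln}\min(1,|\kappa|^n)^{1/(\beta-1)}<\infty$$
for every $\beta>1$. Since $l$ and $\kappa$ do not depend on $\beta$, this is false for large $\beta$.
\end{proof}

\subsection{Remaining issues}

When $r$ is an integer, the proof of Theorem~A also excludes faithful actions which are $C^{r-1}$ with Lipschitz top derivative. In particular our groups never attain their critical regularity. The finitely generated examples of \cite{KK} can be made to attain it, and we do not know whether a finitely presented group can attain a finite critical regularity greater than $2$.

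We also do not know whether the group in Theorem~C can be chosen finitely presented. The argument of \S3 does not apply to it, because $\Z[\lambda]$ has infinite rank.

Finally, the critical regularities of finitely presented groups form a countable set. Theorem~A shows that this set contains every rational number greater than $1$, and also the number $1+\log_2\frac{1+\sqrt5}{2}$, which is transcendental by the Gel'fond--Schneider theorem. A description of the whole set remains open.

\end{document}
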